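\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\U{\mathcal U}
\def\PP{\mathcal P}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\dv{\operatorname{div}}
\def\e{\epsilon}
\def\vp{\varphi}
\def\lam{\lambda}

\begin{document}

\title[Three dimensional steady breathers]{Classification of three dimensional
steady breathers and steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all complete three dimensional steady breathers of the Ricci flow
with bounded curvature. Nothing else is assumed near infinity, and collapsing is
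allowed. Up to scaling, such a breather is flat, a quotient of the cigar times a
line, the Bryant soliton, or one of the flying wings constructed by Lai. The main
step shows that a flying wing is determined by its asymptotic angle. This
completes the classification of three dimensional steady gradient Ricci solitons.

We also prove that, in every dimension, a complete steady breather with bounded,
nonnegative complex sectional curvature is a steady gradient soliton.
\end{abstract}
\maketitle

\section{Statement of results}

Which Ricci flows return to their initial metric? A flow is a \emph{breather} if
$g(t_2)=a\Psi^*g(t_1)$ for some times $t_1<t_2$, a constant $a>0$ and a
diffeomorphism $\Psi$. It is shrinking, steady or expanding according as $a<1$,
$a=1$ or $a>1$. Perelman \cite{P}, after work of Ivey \cite{I} in dimension three,
showed that compact breathers are gradient solitons. Q.~S.~Zhang \cite{Z} extended
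this to a class of noncompact flows, using minimizers of a scaling invariant log
Sobolev functional. He also pointed out that results of this kind serve to
identify long time limits.

Two of the three noncompact cases have since become much clearer. By Lu--Zheng
\cite{LZ}, Y.~Zhang \cite{ZY} and Cheng--Zhang \cite{CZ1}, a complete shrinking
breather with Ricci curvature bounded below is a gradient soliton. Expanding
breathers are gradient solitons under curvature positivity conditions \cite{CZ2},
but not in general, as Topping \cite{T} and L.~Chen \cite{CL} have shown. These
arguments do not reach the steady case. For instance, the soliton produced in
\cite{Z} is always shrinking. For steady breathers there is a partial result in
\cite[Proposition 3.4]{LZ}. Hamilton's theorem on eternal solutions \cite{H3}
applies if the curvature operator is bounded and nonnegative and the scalar
curvature attains its supremum. Brendle's classification \cite{B3} covers the
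noncollapsed three dimensional case.

In this paper we settle the steady case in dimension three by listing all the
breathers. There are two obstacles. First, the scalar curvature is not known
beforehand to have a maximum, and no entropy functional is known to have a
minimizer. Second, the steady gradient solitons themselves have not been
classified. Brendle \cite{B2} proved that the Bryant soliton is the only nonflat,
noncollapsed one. Lai found collapsed ones, the flying wings \cite{L1,L3}, and
proved that every flying wing is $O(2)$-symmetric \cite{L2}. To our knowledge it
has remained open whether there are flying wings besides those she constructed.

Throughout, manifolds are connected and $R$ is the scalar curvature. We write $d_t$
for the distance of $g(t)$, and $C$ for a positive constant that may vary. The
cigar is $\Sigma=(\R^2,dr^2+\tanh^2r\,d\theta^2)$.

\begin{definition}
A complete manifold $(M,g)$ is a \emph{steady gradient soliton} if
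$\Ric=\nabla^2u$ for a smooth function $u$. A \emph{flying wing of angle
$\alpha$} is a three dimensional steady gradient soliton of positive sectional
curvature whose asymptotic cone is a planar sector of angle $\alpha\in(0,\pi)$.
\end{definition}

For each $\alpha\in(0,\pi)$, fix a $\mathbb Z_2\times O(2)$-symmetric flying wing
$\mathcal W_\alpha$ of angle $\alpha$. It exists by \cite{L3}. Our main result is
the following.

\begin{theorem}\label{main}
Let $(M^3,g(t))$, $t\in[t_1,t_2]$, be a complete steady breather with bounded
curvature. Then $(M,g(t))$ is a steady gradient soliton. Up to scaling, it is
isometric to one of the following:

(a) a flat manifold;

(b) $\R\times\Sigma$ or a quotient of it;

(c) the Bryant soliton;

(d) the flying wing $\mathcal W_\alpha$, for exactly one $\alpha\in(0,\pi)$.
\end{theorem}

\begin{remark}
A three dimensional steady gradient soliton has nonnegative sectional curvature
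\cite{Ch}, and $R+|\nabla u|^2$ is constant. So its curvature is bounded, and the
list contains \emph{every} complete three dimensional steady gradient soliton. In
particular, every flying wing has a reflection which exchanges its two edges.
\end{remark}

The theorem also applies to solitons which are not assumed to be gradient, and to
limits of the kind discussed in \cite{Z}.

\begin{corollary}
The following manifolds are, up to scaling, on the list of Theorem \ref{main}.

(a) Every complete $(M^3,g)$ of bounded curvature with
$\Ric+\frac12\mathcal L_Xg=0$ for some vector field $X$.

(b) Every smooth pointed limit of a full sequence $(M^3,g(k),x_k)$,
$k=1,2,\dots$, where $g(t)$, $t\ge0$, is a complete Ricci flow with uniformly
bounded curvature and $d_k(x_k,x_{k+1})$ is bounded.
\end{corollary}

\begin{proof}
In (a), $\langle X,\gamma'\rangle'=-\Ric(\gamma',\gamma')$ along geodesics. So the
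radial part of $X$ grows at most linearly, $X$ is complete, and $g$ generates a
steady breather. In (b), a subsequence of $(M,g(k+t),x_k)$ converges to a flow
$g_\infty(t)$, $t\in[0,1]$. Up to a bounded change of base points, both
$g_\infty(0)$ and $g_\infty(1)$ are limits of the given sequence. Hence they are
isometric.
\end{proof}

Theorem \ref{main} rests on two results, one for each obstacle. The first holds in
all dimensions.

\begin{theorem}\label{thlimit}
Let $(M^n,g(t))$, $t\in\R$, be a complete Ricci flow with uniformly bounded,
nonnegative complex sectional curvature, and let $o\in M$. Suppose $t_i\to\infty$
and $d_0(o,x_i)\le Ct_i$. If $(M,g(t_i+t),x_i)$, $t\in\R$, converges smoothly to a
complete flow, then each time slice of the limit is a steady gradient soliton.

In particular, a complete steady breather with bounded, nonnegative complex
sectional curvature is a steady gradient soliton.
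\end{theorem}

\begin{theorem}\label{thwing}
Two flying wings of the same angle are isometric up to scaling.
\end{theorem}

For Theorem \ref{thlimit} we use Lott's steady version \cite{Lo} of Perelman's
$\mathcal L$-length. Following Chow--Chu \cite{CC}, we regard the matrix Harnack
inequality as nonnegativity of a space-time curvature. It gives a comparison of
Toponogov type. The classical argument for splitting at infinity then produces a
space-time line in the limit, and the Busemann function of this line is a soliton
potential.

Theorem \ref{thwing} is the harder one. Its counterpart for translators of mean
curvature flow is due to Hoffman--Ilmanen--Mart\'in--White \cite{HIMW}.
Hypersurfaces can be slid until they touch, but two Ricci solitons have no common
ambient space. We replace the ordering of hypersurfaces by the existence of a
$1$-Lipschitz map of degree one. Such a bound is preserved by the harmonic map
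heat flow between Ricci flows when the target is nonnegatively curved. Lipschitz
bounds along this flow were used for rigidity on closed manifolds by Lee--Tam
\cite{LT} and Lee--Wan \cite{LW}.

Starting from Lai's results \cite{L2}, we prove that the edges of a wing are
asymptotic to straight lines in natural coordinates. This gives an asymptotic
isometry between two wings of the same angle. We make it almost $1$-Lipschitz by
pushing a large region toward the tip. The heat flow then undoes the push very
slowly. Either the Lipschitz bound becomes critical on the way, or the push
disappears. In both cases we obtain an isometry.

\section{Preliminaries and straightness of the edges of a flying wing}

Up to and including Lemma \ref{leline}, $(M^n,g(t))$, $t\in\R$, is a flow as in
Theorem \ref{thlimit}. By Shi's estimates all derivatives of curvature are
bounded. By \cite[Lemma 8.3]{P} and $\Ric\ge0$,
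\begin{equation}\label{dist}
0\le d_s-d_t\le C(t-s),\qquad s\le t.
\end{equation}
The Harnack inequality of Hamilton \cite{H2}, extended to nonnegative complex
sectional curvature by Brendle \cite{B1}, says that for all vectors $v,w$,
\begin{align*}
Z(v,w):={}&(\partial_t\Ric+\Ric^2-\tfrac12\nabla^2R)(w,w)\\
&+2\nabla_v\Ric(w,w)-2\nabla_w\Ric(v,w)+\Rm(v,w,v,w)\ \ge\ 0.
\end{align*}

For a curve $\sigma:[a,b]\to M$ put
\[
\ell=|\sigma'(t)|^2_{g(t)}+R(\sigma(t),t),\qquad \A(\sigma)=\int_a^b\ell\,dt .
\]
We identify $\sigma(t)$ with the space-time point $(\sigma(t),t)$. Let $L(p,q)$ be
the least action of a curve from $p$ to a later point $q$. This function is
continuous, minimizers exist, and
\begin{equation}\label{Lup}
L((x,s),(y,t))\le \frac{d_s(x,y)^2}{t-s}+C(t-s).
\end{equation}
Critical curves of $\A$, which we call $\A$-geodesics, satisfy
$D_tv=2\Ric(v)+\frac12\nabla R$ with $v=\sigma'$. Along them,
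\begin{equation}\label{ell}
\ell'=\partial_tR+2\langle\nabla R,v\rangle+2\Ric(v,v)=2\sum_iZ(v,e_i),
\qquad 0\le\ell'\le C(1+\ell).
\end{equation}

Let $\eta$ be an $\A$-geodesic. Choose an orthonormal frame along it with
$D_tE_i=\Ric(E_i)$, and give the point $\exp^{g(t)}_{\eta(t)}(\xi^iE_i)$ the
coordinate $\xi$. Set $\Theta(\xi,t)=2\langle\eta',\xi\rangle+\Ric(\xi,\xi)$.

\begin{lemma}\label{lefermi}
For a curve $\xi(t)$ near $\eta$,
\[
\ell=\ell_\eta+\frac{d}{dt}\Theta(\xi(t),t)+|\dot\xi|^2-Z(\eta',\xi)+\mathcal E .
\]
Here $\mathcal E$ is a polynomial of degree at most two in $\dot\xi$. Its
coefficients are smooth and $O(|\xi|^2)$, and its constant term is $O(|\xi|^3)$.
\end{lemma}

\begin{proof}
This is the computation of \cite[Section 7]{P} without the weight. Write $v=\eta'$
and $Y=\xi^iE_i$, and expand $\ell$ in $\e$ along the curves $\e\xi(t)$. The
coefficient of $\e$ is
$2\langle D_tY,v\rangle+\langle\nabla R,Y\rangle=\frac d{dt}2\langle v,Y\rangle$.
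That of $\e^2$ is
\[
|D_tY|^2-\Rm(v,Y,v,Y)+2\nabla_Y\Ric(Y,v)-\nabla_v\Ric(Y,Y)+\tfrac12\nabla^2R(Y,Y).
\]
Insert $D_tY=\dot\xi+\Ric(Y)$ and subtract
\[
\tfrac d{dt}\Ric(Y,Y)=(\partial_t\Ric+\nabla_v\Ric)(Y,Y)+2\Ric(D_tY,Y).
\]
What is left is $|\dot\xi|^2-Z(v,Y)$. The form of $\mathcal E$ follows because
$g_{ij}=\delta_{ij}+O(|\xi|^2)$.
\end{proof}

Suppose $\eta$ minimizes from $\eta(s)$ to $q=\eta(T)$, and extend it slightly
before time $s$. Join a point $(\xi,t)$ near $\eta(s)$ to $q$ by the curve
$\tau\mapsto\frac{T-\tau}{T-t}\xi$. Since $Z\ge0$,
\begin{equation}\label{support}
L((\xi,t),q)\le \A(\eta|_{[t,T]})-\Theta(\xi,t)+\frac{|\xi|^2}{T-t}+O(|\xi|^3),
\end{equation}
with equality at $\eta(s)$. If $q$ lies in the past, the same bound holds for
$L(q,(\xi,t))$ with $\A(\eta|_{[T,t]})$, $+\Theta$ and $t-T$.

\begin{lemma}\label{lespeed}
If $\eta:[a,b]\to M$ is minimizing and $b-a\ge2$, then
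$\ell\le C\big(1+\A(\eta)/(b-a)\big)$ on $[a,b]$.
\end{lemma}

\begin{proof}
Let $\chi=\min\{1,t-a,b-t\}$. Sum the second variations in the directions
$\chi E_i$. By Lemma \ref{lefermi} and \eqref{ell},
\[
\ell(b-1)-\ell(a+1)\le\int\chi^2\ell'\,dt\le2n\int\chi'^2\,dt=4n .
\]
By \eqref{ell} again, $\max\ell=\ell(b)\le C(1+\ell(a))$ and
$\ell(a)\le\A(\eta)/(b-a)$.
\end{proof}

The next lemma is our substitute for Toponogov's theorem.

\begin{lemma}\label{letop}
Let $\sigma:[0,t_1]\to M$ be an $\A$-geodesic. Let $\eta_0$ be a minimizer from
$\sigma(0)$ to a point $q$ at time $T\ge2t_1$, and put
$\e=|\sigma'(0)-\eta_0'(0)|$. Then $G(t)=\A(\sigma|_{[0,t]})+L(\sigma(t),q)$
satisfies
\[
G(t_1)-G(t)\le4\e^2(t_1-t),\qquad 0\le t\le t_1 .
\]
\end{lemma}

\begin{proof}
Fix $s\in[0,t_1]$ and a minimizer $\eta$ from $\sigma(s)$ to $q$. Put
$k=|\sigma'(s)-\eta'(s)|^2$, and let $\xi(t)$ be the coordinate of $\sigma(t)$
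relative to $\eta$. Then $\xi(s)=0$ and $|\dot\xi(s)|^2=k$. The Euler--Lagrange
equation of the expression in Lemma \ref{lefermi} gives $\ddot\xi(s)=0$. Hence,
with oriented integrals,
\[
\A(\sigma|_{[s,t]})=\A(\eta|_{[s,t]})+\Theta(\xi(t),t)+k(t-s)+O(|t-s|^3).
\]
Adding \eqref{support}, we get
\begin{align*}
G(t)-G(s)&\le k(t-s)+\frac{k(t-s)^2}{T-t}+O(|t-s|^3)\\
&=k(T-s)^2\Big(\frac1{T-t}-\frac1{T-s}\Big)+O(|t-s|^3).
\end{align*}
So $G$ is a concave function of $1/(T-t)$. Taking $s=0$ shows that its slopes are
at most $\e^2T^2$. The lemma follows since $T-t\ge T-t_1\ge T/2$.
\end{proof}

A \emph{line} is a curve $\sigma:\R\to M$ which minimizes $\A$ on every compact
interval.

\begin{lemma}\label{leline}
If the flow contains a line $\sigma$, then each time slice is a steady gradient
soliton.
\end{lemma}

\begin{proof}
Fix $t$. For $T>|t|$ put
\[
b_T^+(z)=L((z,t),\sigma(T))-\A(\sigma|_{[t,T]}),\qquad
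b_T^-(z)=L(\sigma(-T),(z,t))-\A(\sigma|_{[-T,t]}).
\]
By the triangle inequality these functions are nonincreasing in $T$ and their sum
is nonnegative. So they have finite limits $b^\pm$, which vanish at $\sigma(t)$.
Along a unit speed geodesic $\gamma$ of $g(t)$, \eqref{support} gives
\[
(b_T^\pm\circ\gamma)''\le\mp2\Ric(\gamma',\gamma')+\frac{2}{T-|t|}
\]
in the support sense. Pointwise limits preserve concavity, so
$(b^\pm\circ\gamma)''\le\mp2\Ric(\gamma',\gamma')$. Thus $b^++b^-$ is concave and
nonnegative on a complete manifold. It is therefore constant, hence zero. It
follows that $(b^-\circ\gamma)''=2\Ric(\gamma',\gamma')$ along all geodesics.

In particular $b^-$ is locally both semiconvex and semiconcave, so it is
differentiable. Integrating the last identity along radial geodesics shows that it
is smooth. Take $u=b^-/2$.
\end{proof}

For the rest of this section $(M^3,g,u)$ is a flying wing. We use the following
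results of Lai, which are stated in the introduction of \cite{L2}.

\begin{theorem}[Lai]\label{thlai}
A three dimensional steady gradient soliton of positive sectional curvature is
either the Bryant soliton, up to scaling, or a flying wing. After scaling, a flying
wing of angle $\alpha$ has the following properties.

(a) The function $u$ has a critical point $p$.

(b) The group $O(2)$ acts isometrically, fixing a complete geodesic $\Gamma$ with
$\Gamma(0)=p$. Thus $g=g_N+\vp^2d\theta^2$ off $\Gamma$, where $N$ is a half plane
with boundary $\Gamma$ and $\theta$ has period $2\pi$.

(c) Let $d=d(\cdot,\Gamma)$ and $z_j\to\infty$. Then $(M,g,z_j)$ subconverges
smoothly to $\R\times\Sigma$ if $d(z_j)$ is bounded, and to $\R^2\times S^1$ if
$d(z_j)\to\infty$.

(d) $\lim_{s\to\pm\infty}R(\Gamma(s))=4=R(p)\sin^2(\alpha/2)$.

(e) $R\le Ce^{-d}$.
\end{theorem}

We always use this scaling, and we set
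\[
u(p)=0,\qquad c=R(p)=R+|\nabla u|^2,\qquad \beta=\sqrt{c-4}>0 .
\]
The constants $c$ and $\beta$ depend only on $\alpha$. The function $u$ is strictly
convex, proper and $O(2)$-invariant. The two halves $\Gamma_\pm$ of $\Gamma$, called
the \emph{edges}, are orbits of the flow $\Phi_t$ of $\nabla u$. In a limit
$\R\times\Sigma$ along an edge, let $s$ be the outward coordinate on $\R$. Then
$\vp$ converges to $\tanh r$. After subtracting constants, $u$ converges to
$\beta s+2\ln\cosh r$, because $\nabla^2u=\Ric$ and $|\nabla u|^2=c-R$.

\begin{lemma}\label{lecoord}
There are coordinates $(x,y)\in(0,\infty)\times\R$ on the interior of $N$, with
$x=u/\sqrt c$ and $\langle\nabla u,\nabla y\rangle=0$, which have the following
properties.

(a) The set $\U=\{\vp\ge\frac12\}$ equals $\{x\ge E(y)\}$ for a smooth function
$E$. Off $\U$ the function $d$ is bounded. On $\U$,
\begin{gather*}
C^{-1}(x-E(y))\le d\le C(1+x-E(y)),\\
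|g-dx^2-dy^2-d\theta^2|+|\nabla\vp|+|\nabla^2x|+|\nabla^2y|\le Ce^{-d/2},
\end{gather*}
and all higher derivatives of $x$ and $y$ are bounded. Moreover $\vp<1$.

(b) In a limit along $\Gamma_\pm$, after subtracting constants, $\sqrt c\,y$
converges smoothly off the axis to $\pm(2s-\beta\ln\sinh r)$. In particular
$E'(y)\to\pm\beta/2$ as $y\to\pm\infty$.
\end{lemma}

\begin{proof}
Along a shortest geodesic $\gamma$ from $\Gamma$ we have $u'(0)=0$ and
$u''=\Ric(\gamma',\gamma')>0$. By Theorem \ref{thlai}(c), $u''\ge C^{-1}$ on
$[0,1]$. Hence $d$ increases along $\Phi_t$ at a rate at least
$C^{-1}\min\{d,1\}$. By Theorem \ref{thlai}(e), Shi's estimates and interpolation,
$|\nabla^k\Rm|\le C_ke^{-d/2}$. These quantities are thus integrable along forward
orbits off $\Gamma$. It follows that all derivatives of $\Phi_t$, $t\ge0$, are
uniformly bounded on $\{d\ge\frac12\}$.

Let $\mathbf e$ be a unit vector field on the interior of $N$ orthogonal to
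$\nabla u$. The distance between neighboring orbits grows at the logarithmic rate
$\Ric(\mathbf e,\mathbf e)$. So we may label the orbits by a parameter $y$ which
measures their separation at $t=\infty$. Then
\begin{equation}\label{chart}
g=\frac{c}{c-R}\,dx^2+J^2dy^2+\vp^2d\theta^2,\qquad
\ln J=-\int_0^\infty\Ric(\mathbf e,\mathbf e)\circ\Phi_t\,dt .
\end{equation}

The function $\vp$ is concave on $N$, since the curvature is positive. Hence
$\vp\le d$ and $|\nabla\ln\vp|\le1/d$. Let $\Ric_\theta$ be the Ricci curvature in
the unit circle direction. The warped product formula and the soliton equation
give
\begin{equation}\label{rtheta}
\Ric_\theta=-\Delta_N\vp/\vp=\langle\nabla u,\nabla\vp\rangle/\vp .
\end{equation}
So along each orbit $\vp$ increases strictly from $0$ to a limit $\vp_\infty(y)$,
and $\ln(\vp_\infty/\vp)=O(e^{-d})$ for $d\ge\frac12$. The limit does not depend on
$y$, because $|\partial_y\ln\vp|\le1/d$. Comparison with $\tanh r$ far out along an
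edge shows that $\vp_\infty=1$. By concavity, $|\nabla\vp|=O(e^{-d})$ as well.

Each orbit therefore crosses $\{\vp=\frac12\}$ once and transversally. This defines
$E$. On $\U$, both $x$ and $d$ increase along orbits at rates between two positive
constants. Now (a) follows from \eqref{chart}, from $\nabla^2x=\Ric/\sqrt c$, and by
differentiating $\nabla y=\mathbf e/J$.

By dominated convergence, \eqref{chart} passes to the limits along the edges. On
$\R\times\Sigma$ the function $(2s-\beta\ln\sinh r)/\sqrt c$ is constant on orbits,
and the length of its gradient tends to $1$ as $r\to\infty$. So it is the limit of
$y$, up to sign. In particular $y$ is unbounded on each of the two ends of the curve
$\{\vp=\frac12\}$, and its range is $\R$. This proves (b).
\end{proof}

Part (b) gives the asymptotic directions of the edges. We will need asymptotic
lines.

\begin{proposition}\label{prstraight}
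The limits $a^\pm=\lim_{y\to\pm\infty}\big(E(y)-\frac\beta2|y|\big)$ exist and are
finite.
\end{proposition}

\begin{proof}
Let $K>0$ be the Gauss curvature of $N$. The double of $N$ is a complete, totally
geodesic surface in $M$. So $\int_NK<\infty$ by the Cohn-Vossen inequality. We have
$R=2K+2\Ric_\theta$ and $\Delta_Nu=2K+\Ric_\theta$. Together with \eqref{rtheta},
this gives two identities on $N$:
\begin{equation}\label{laws}
\dv(\vp\nabla u+2\nabla\vp)=2K\vp,\qquad \dv(\vp^{-1}\nabla u)=2K\vp^{-1}.
\end{equation}

{\it Step 1. The function $u(\Gamma(s))-\beta|s|$ converges as $s\to\pm\infty$.}

On each edge let $\omega=|\nabla u|$, regarded as a function of $u$. It increases
to $\beta$. By \eqref{laws}, the vector field
\[
V=(\vp^{-1}-\vp)\nabla u-2\nabla\vp
\]
has nonnegative divergence. We apply the divergence theorem on the region
$\{u_0\le u\le u_1,\ \vp\ge e^{-u/4}\}$, where $u_0$ is large and fixed.

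By Theorem \ref{thlai}(c), near each edge $(u,\vp)$ is a uniformly smooth chart on
$\{u\ge u_0,\ 0\le\vp\le\frac34\}$. It is orthogonal along $\vp=0$, where
$|\nabla\vp|=1$. Using \eqref{rtheta}, the fluxes of $V$ toward larger $\vp$ across
a level curve of $\vp$, and toward larger $u$ across a level curve of $u$, are
\[
\Big(\frac{\Ric_\theta-2}{\omega}+O(\vp)\Big)du
\qquad\text{and}\qquad
\Big(\frac\omega\vp+O(1)\Big)d\vp .
\]
Here $\Ric_\theta$ is evaluated on the edge. So the flux entering through the curve
$\vp=e^{-u/4}$ near this edge is
\[
\int_{u_0}^{u_1}\Big(\frac{\Ric_\theta-2}{\omega}+\frac\omega4\Big)du+O(1).
\]
The flux leaving through the adjacent arc of $\{u=u_1,\ \vp\le\frac12\}$ is
$\frac14\omega(u_1)u_1+O(1)$. The flux through $\{u=u_1\}\cap\U$ is $O(1)$, because
$|V|\le Ce^{-(x-E(y))/C}$ there and $E'\to\pm\beta/2$. Summing over the two edges,
\begin{equation}\label{flux}
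\sum_\pm\int_{u_0}^{u_1}\frac{\Ric_\theta-2}{\omega}\,du
\le\frac14\sum_\pm\int_{u_0}^{u_1}(\beta-\omega)\,du+C .
\end{equation}

On an edge, $\Ric(\Gamma',\Gamma')=\omega\,d\omega/du$, and
\[
2\Ric_\theta+\Ric(\Gamma',\Gamma')=R=4+\beta^2-\omega^2 .
\]
Hence
\[
\frac{\Ric_\theta-2}{\omega}=\frac{\beta^2-\omega^2}{2\omega}-\frac12\frac{d\omega}{du}
\ge\beta-\omega-\frac12\frac{d\omega}{du}.
\]
With \eqref{flux} this gives $\int_{u_0}^\infty(\beta-\omega)\,du<\infty$ on both
edges. Since $du=\omega\,d|s|$, Step 1 follows.

{\it Step 2. The transverse coordinate.}

For large $s$, let $z_s$ be the point near $\Gamma(s)$ with $\vp(z_s)=\frac12$ and
$u(z_s)=u(\Gamma(s))$. Let $\gamma_s$ be the level arc of $u$ from $\Gamma(s)$ to
$z_s$, followed by the forward orbit of $z_s$. Integrate the first identity of
\eqref{laws} over the region between $\gamma_{s_0}$ and $\gamma_s$.

The flux entering through $\Gamma$ is $2(s-s_0)$. The flux leaving at $x=\infty$ is
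$\sqrt c\,(y(z_s)-y(z_{s_0}))$. The flux through $\gamma_s$ converges as
$s\to\infty$, by Theorem \ref{thlai}(c) and dominated convergence. Indeed, along the
orbit only the term $2\nabla\vp=O(e^{-d})$ contributes. The integral of $2K\vp$ also
converges. Therefore $\sqrt c\,y(z_s)-2s$ converges.

By Step 1, so does $\sqrt c\,x(z_s)-\beta s$. As $x(z_s)=E(y(z_s))$, the limit $a^+$
exists. The other edge is treated in the same way.
\end{proof}

We introduce the approximate distances to the two edges,
\[
h_\pm=\frac{2x\mp\beta y}{\sqrt c},\qquad h=\min\{h_+,h_-\},
\]
and put $h=-\infty$ on $\Gamma$. By Lemma \ref{lecoord} and Proposition
\ref{prstraight}, $h$ is bounded above off $\U$, and there is
$\kappa\in(0,\frac18]$ such that on $\U$
\begin{equation}\label{hd}
C^{-1}h-C\le d\le Ch+C,\qquad e^{-d/2}\le Ce^{-2\kappa h}.
\end{equation}

\section{Proof of the theorems}

We first prove Theorem \ref{thlimit}. Then we give four lemmas on maps between
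flying wings, and deduce Theorems \ref{thwing} and \ref{main}.

\begin{proof}[\bf Proof of Theorem \ref{thlimit}]
Let $\sigma_i$ be a minimizer from $(o,0)$ to $q_i=(x_i,t_i)$. By \eqref{Lup} and
Lemma \ref{lespeed}, these curves have uniformly bounded speed. Pass to a
subsequence for which $t_{i+1}\ge2t_i$ and $\sigma_i'(0)$ converges. Then
$\e_i=|\sigma_i'(0)-\sigma_{i+1}'(0)|\to0$.

Let $\zeta_i$ be $\sigma_i$ followed by a minimizer from $q_i$ to $q_{i+1}$. Since
$d_{t_i}(x_i,x_{i+1})\le C(t_{i+1}-t_i)$, the second piece also has uniformly
bounded speed. Fix $T>0$. Lemma \ref{letop}, with $\sigma=\sigma_i$ and
$q=q_{i+1}$, says that
\[
\A(\zeta_i|_{[t_i-T,\,t_{i+1}]})-L(\zeta_i(t_i-T),q_{i+1})\le4T\e_i^2 .
\]
So the action of $\zeta_i$ on $[t_i-T,t_i+T]$ exceeds the minimum by at most
$4T\e_i^2$. The curves $\zeta_i(t_i+t)$ therefore subconverge to a line in the
limit flow. Now Lemma \ref{leline} applies.

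Next let $g(t)$ be a steady breather, normalized so that $g(1)=\Psi^*g(0)$. Extend
it to all times by $g(t+k)=(\Psi^k)^*g(t)$, $k\in\mathbb Z$. The extension is
smooth, since the equation determines all time derivatives. Put $x_k=\Psi^{-k}(o)$.
For $1\le j\le k$,
\[
d_k(x_{j-1},x_j)\le d_j(x_{j-1},x_j)=d_0(\Psi(o),o).
\]
By \eqref{dist}, $d_0(o,x_k)\le Ck$. Each pointed flow $(M,g(k+t),x_k)$ is isometric
to $(M,g(t),o)$, so the first part applies to $g(t)$ itself.
\end{proof}

Now let $M_1$ and $M_2$ be flying wings of the same angle, scaled as in Theorem
\ref{thlai}. They share the constants $c$ and $\beta$, and we use one $\kappa$ for
both. Other objects carry an index where needed, and $X_i=(x_i,y_i)$. From here on
$d_i$ is the distance to the axis in $M_i$. Choose $m,b\in\R$ such that
\begin{equation}\label{align}
a_1^\pm+m=a_2^\pm\pm\tfrac\beta2b .
\end{equation}
Exchanging the two wings changes the sign of $m$. So we may assume that $m\ge0$.

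\begin{lemma}\label{lemodel}
There is a smooth proper map $F_*:M_1\to M_2$ of degree one, with bounded
derivatives, such that $\|dF_*\|\to1$ at infinity. Where $h_1$ is large, $F_*$ is the
translation
\[
\Pi(x,y,\theta)=(x+m,\,y+b,\,\theta).
\]
Also $d_2\circ F_*$ is bounded on every set where $d_1$ is bounded.
\end{lemma}

\begin{proof}
Far out along each edge, $(u,\vp\cos\theta,\vp\sin\theta)$ is a smooth chart on
$\{\vp\le\frac34\}$. Let $\Pi'$ be the map which adds $\sqrt c\,m$ to $u$ in these
charts.

Take points on $\{\vp_1=\frac12\}$ and $\{\vp_2=\frac12\}$ with $\theta=0$ and
$y_2=y_1+b\to\pm\infty$. By \eqref{align}, $x_2-x_1\to m$ at these points. Based
there, both wings converge to $\R\times\Sigma$. The map $\Pi'$ converges smoothly to
the identity. By Lemma \ref{lecoord}(b), so does $\Pi$ off the axis.

Outside a large compact set, let $F_*=\Pi'$ where $\vp_1\le\frac12$, and $F_*=\Pi$
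where $\vp_1\ge\frac23$. In between, interpolate in the above chart with a cutoff
function of $\vp_1$. Extend $F_*$ smoothly over the compact set, which is possible
because $M_2$ is diffeomorphic to $\R^3$. We have $\|dF_*\|\to1$ along divergent
sequences with $d_1$ bounded, by the previous paragraph. The same holds when
$d_1\to\infty$, by Lemma \ref{lecoord}(a). A point with $h_2$ large has exactly one
preimage, which is regular. So the degree is one for suitable orientations.
\end{proof}

We evolve maps $F:M_1\to M_2$ by
\begin{equation}\label{hmf}
\partial_tF=\tau(F)+dF(\nabla u_1)-\nabla u_2\circ F,
\end{equation}
where $\tau$ is the tension field. Equivalently,
$\Phi_t^2\circ F\circ\Phi^1_{-t}$ is a harmonic map heat flow between the Ricci
flows $(\Phi^i_{-t})^*g_i$. Both wings have bounded geometry, and $\nabla u_i$ is
bounded with all its derivatives. So the standard theory applies; see for instance
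\cite[Section 2]{CZhu}. A map with bounded derivatives has a short time solution
with bounded derivatives. The solution continues as long as $|dF|$ stays bounded,
and a bound on $|dF|$ gives interior estimates of all orders. The maximum principle
holds for bounded functions.

Let $\lam_1\ge\lam_2\ge\lam_3\ge0$ be the singular values of $dF$. Choose orthonormal
bases with $dF(e_k)=\lam_k\bar e_k$. Put
\[
\PP=\partial_t-\Delta-\nabla_{\nabla u_1}.
\]
For a function $f$ on $M_2$ the chain rule gives
\begin{equation}\label{chain}
\PP(f\circ F)=-\sum_k\lam_k^2\,\nabla^2f(\bar e_k,\bar e_k)
-\langle\nabla u_2,\nabla f\rangle .
\end{equation}
Since $\Delta u_i+|\nabla u_i|^2=c$, the function $w=u_2\circ F-u_1$ satisfies
\begin{equation}\label{eqw}
\PP w=\sum_k(1-\lam_k^2)\Ric(\bar e_k,\bar e_k).
\end{equation}

Let $Q=g_1-F^*g_2$. We apply $\PP$ to $Q$ using Uhlenbeck's time derivative, which
preserves the metric of the domain flow. The Ricci term of the domain then cancels
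from the Bochner formula, and the evolving target contributes
$2\Ric(dF(v),dF(v))$. The result is
\begin{equation}\label{eqQ}
(\PP Q)(v,v)=2|\nabla dF(v,\cdot)|^2
+2\sum_k(1-\lam_k^2)\Rm(dF(v),\bar e_k,dF(v),\bar e_k).
\end{equation}
Take $v=e_1$. The term $k=1$ vanishes, and the two remaining sectional curvatures
are positive with sum at most $R_2/2$. So, as long as $\lam_1^2\le2$,
\begin{equation}\label{eqlam}
\PP\lam_1^2\le2(\lam_2^2-1)_+\,R_2\circ F
\end{equation}
in the support sense. Thus a Lipschitz bound slightly above $1$ can only
deteriorate where the \emph{second} singular value exceeds $1$. The next lemma
describes the borderline case.

\begin{lemma}\label{lerigid}
Let $M'$ be $M_1$, $\R\times\Sigma$ or $\R^2\times S^1$. Let $M''$ be $M_2$ or
$\R\times\Sigma$. Give each a soliton potential. Suppose $F:M'\times(-1,0]\to M''$
solves \eqref{hmf} with $\lam_1\le1$, and $\lam_2=1$ at some point at time $0$. Then
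either $M_1$ and $M_2$ are isometric, or $M'=M''=\R\times\Sigma$ and $r\circ F=r$ at
some time.
\end{lemma}

\begin{proof}
Both $Q$ and the right side of \eqref{eqQ} are nonnegative. We use Hamilton's strong
maximum principle \cite[Lemma 8.2]{H1}, whose proof is local. It gives an earlier
time at which $\ker Q$ is a parallel distribution of rank at least two, and the
right side of \eqref{eqQ} vanishes on $\ker Q$.

If the rank is three, $F$ is a local isometry at that time. It is an isometry,
since $M''$ is simply connected. This gives one of the two conclusions.

If the rank is two, then $\lam_3<1$, and \eqref{eqQ} gives
$\Ric(\bar e_3,\bar e_3)=0$. So $M''=\R\times\Sigma$ and $\bar e_3=\pm\partial_s$.
The leaves of $\ker Q$ are complete and totally geodesic, and $F$ maps them by local
isometries to slices $\{s\}\times\Sigma$. Hence they are cigars, mapped
isometrically. Thus $M'$ is locally reducible and not flat. So $M'=\R\times\Sigma$,
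the leaves are its slices, and $r\circ F=r$.
\end{proof}

We now choose the initial map. Fix $\e\in(0,1)$, and let $\eta\in(0,\frac14]$ be a
small parameter. There is a compact set outside which $\|dF_*\|\le1+\eta$. For
$T\ge0$ the map $\Phi^2_{-T}$ is $1$-Lipschitz. Since $\Ric>0$ and the sublevel sets
of $u_2$ are compact, its differential tends to $0$ on compact sets as
$T\to\infty$.

Choose a smooth nonincreasing function $S_0(x)$ with $|S_0'|,|S_0''|\le\eta$. We take
it equal to a very large constant on a half line containing the $x$-values of the
compact set above, and equal to $m+\e$ for large $x$. Set
\[
F_0(z)=\Phi^2_{-S_0(x_1(z))/\sqrt c}\,\big(F_*(z)\big).
\]
Since $|\nabla u_2|\le\sqrt c$ and $|\nabla x_1|\le1$, we obtain
\begin{equation}\label{lip0}
\|dF_0\|\le1+2\eta .
\end{equation}
Let $F$ be the solution of \eqref{hmf} starting at $F_0$. Each $F(\cdot,t)$ is
properly homotopic to $F_*$, so it is onto.

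Let $S(x,t)$ be the bounded solution of $S_t=S_{xx}+\sqrt c\,S_x$ on $\R$ with initial
value $S_0$. Then
\[
S\ge m+\e>0,\qquad -\eta\le S_x\le0,\qquad |S_{xx}|\le\eta,
\]
and $S\to m+\e$ uniformly on $\{x\ge0\}$ as $t\to\infty$. Regard $S$ as a function on
$M_1\times[0,\infty)$ through $x=x_1$. Then $\PP S=S_{xx}R_1/c$. We expect $F$ to
stay close to $\Pi$ followed by an inward shift of size $S$. So we define, on
$M_1\times[0,\infty)$,
\[
D_\pm=h_\pm-\frac{2S}{\sqrt c},\qquad D=\min\{D_+,D_-\},\qquad
W=X_2\circ F-X_1-(m-S,\,b).
\]
Note that $\sup S$ may tend to infinity as $\eta\to0$. It is essential that the
constants below do not depend on it.

We also need a barrier on $M_2$. Let $B=e^{-\kappa h_+}+e^{-\kappa h_-}$. As
$h\to\infty$ we have $\langle\nabla u,\nabla h_\pm\rangle\to2$, $|\nabla h_\pm|\to1$
and $\nabla^2h_\pm\to0$. Suppose $\lam_1^2\le2$. Then \eqref{chain} and
$\kappa\le\frac18$ give $\PP(B\circ F)\ge\kappa B\circ F$ wherever $h_2\circ F$ is
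large. Also $R_2\le CB$ where $h_2$ is large.

Let $\chi$ be smooth, concave and nondecreasing, with $\chi(s)=s$ for $s\le1$ and
$\chi$ constant for $s\ge2$. For a small fixed $\delta>0$ put $Y=\chi(B/\delta)$,
extended by a constant across the axis. Then $0<Y\le2$, and whenever
$\lam_1^2\le2$,
\begin{equation}\label{barrier}
\PP(Y\circ F)\ge0\ \text{ everywhere},\qquad
\PP(Y\circ F)\ge6R_2\circ F\ \text{ where }Y\circ F<1 .
\end{equation}
By \eqref{hd}, $Y$ is bounded away from $0$ on a set if and only if $d_2$ is bounded
on it.

\begin{lemma}\label{leposition}
There are constants $H$ and $C$, independent of $\eta$, $S_0$ and $t_0$, with the
following property. If $F$ exists on $[0,t_0]$ with $\lam_1^2\le2$, then on this
interval

(a) $F\in\U_2$ and $|W|\le Ce^{-\kappa D}$ wherever $D\ge H$;

(b) $d_2\circ F\le C$ wherever $D\le H$.
\end{lemma}

\begin{proof}
(a) We will choose $\Lambda\ge1$ first, and then $H$ much larger than $\Lambda$.
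Along $\Phi^2_{-t}$ the coordinate $y$ is constant, and $x$ decreases at the rate
$\sqrt c-R/\sqrt c$. Integrating and using \eqref{hd}, we find
\begin{equation}\label{W0}
|W|\le Ce^{-2\kappa D}\qquad\text{at }t=0,\text{ where }D\ge H-\Lambda .
\end{equation}

Suppose that on a time interval $[0,t']$ we have $F\in\U_2$ and $|W|\le1$ wherever
$D\ge H$. Since $\partial_xD\ge2/\sqrt c$, a point with $H-\Lambda\le D\le H$ is
joined to $\{D=H\}$, at the same time, by an $x$-segment of length at most
$C\Lambda$. The image of this segment has length at most $C\Lambda$, and it has an
end point with $h_2\ge H-C$. For $H$ large it therefore stays in $\U_2$. So on
$\{D\ge H-\Lambda\}$,
\[
|W|\le C_1\Lambda,\qquad h_2\circ F\ge D-C\Lambda,\qquad h_1\ge D ,
\]
where $C_1\ge1$ does not depend on $\Lambda$ or $H$.

We have $\Delta x+\langle\nabla u,\nabla x\rangle=\sqrt c$ and
$\langle\nabla u,\nabla y\rangle=0$ on both wings. So \eqref{chain}, Lemma
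\ref{lecoord} and \eqref{hd} give, on the same set and for $H$ large,
\[
|\PP W|\le Ce^{C\Lambda}e^{-2\kappa D}\le\kappa e^{-\kappa D}.
\]
There we also have $\PP D_\pm=-2+O(e^{-2\kappa D})$ and $|\nabla D_\pm|\le2$. Hence
$B_1=e^{-\kappa D_+}+e^{-\kappa D_-}$ satisfies $\PP B_1\ge\kappa B_1$. Compare the
component of $W$ in any unit direction with $C_1\Lambda e^{\kappa(H-\Lambda)}B_1$. By
\eqref{W0} and the maximum principle,
\[
|W|\le2C_1\Lambda\,e^{-\kappa(D-H+\Lambda)}
\qquad\text{where }D\ge H-\Lambda,\ t\le t' .
\]
Choose $\Lambda$ so that $2C_1\Lambda e^{-\kappa\Lambda}\le\frac12$. Then our
assumption is strictly improved. It holds at $t=0$ by \eqref{W0}, and $\partial_tF$
and $\partial_tS$ are bounded. So it holds on all of $[0,t_0]$, and (a) follows.

(b) We check the bound on the parabolic boundary of $\{D\le H\}$. On $\{D=H\}$ it
follows from (a). At $t=0$, suppose $h_2(F_0(z))$ is large. Following $\Phi^2_t$
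forward for the time $S_0/\sqrt c$ gives
\[
h_2(F_*(z))\ge h_2(F_0(z))+2S_0/\sqrt c-C .
\]
By Lemma \ref{lemodel} we then have $F_*(z)=\Pi(z)$, and so
$D(z,0)\ge h_2(F_0(z))-C$. Thus $d_2\circ F_0\le C$ where $D\le H$.

It follows that $Y\circ F\ge C^{-1}$ on the parabolic boundary. By \eqref{barrier}
the same holds throughout $\{D\le H\}$, which proves (b).
\end{proof}

The next lemma uses the positivity of the shift $S$. It forces strict contraction
across the edges.

\begin{lemma}\label{lemargin}
Suppose $M_1$ and $M_2$ are not isometric, and let $A>0$. The following holds for all
sufficiently small $\eta$. If $F$ exists on $[0,t_0]$, where $t_0\ge1$, and
$\lam_1^2\le1+A\eta$ there, then $\lam_2<1$ at all points $(z,t_0)$ where
$Y\circ F\ge1$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_j\to0$, solutions $F_j$ and points $(z_j,t_j)$ with
$t_j\ge1$, at which $\lam_2\ge1$ and $d_2\circ F_j\le C$. Base the domain at $z_j$ and
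the target at $F_j(z_j,t_j)$, and translate $t_j$ to $0$. A subsequence converges to a
solution $F_\infty$ as in Lemma \ref{lerigid}. So both limit spaces are
$\R\times\Sigma$, and
\begin{equation}\label{rr}
r\circ F_\infty=r\quad\text{at some time.}
\end{equation}
In particular, we may assume that $z_j$ diverges within bounded distance of one edge.

The oscillation of $S$ on bounded space-time neighborhoods of $(z_j,t_j)$ tends to
zero. So we may assume that $S$ converges there to a constant
$S_*\in[m+\e,\infty]$. If $S_*=\infty$, then $D\to-\infty$ on these neighborhoods.
By Lemma \ref{leposition}(b), $r\circ F_\infty$ is bounded. This contradicts
\eqref{rr}.

Suppose $S_*<\infty$. Consider $G_i=x_i-E_i(y_i)$ on $M_i$. It is the increase of
$u_i/\sqrt c$ along an orbit, counted from the crossing of $\{\vp_i=\frac12\}$. Hence
$G_1$ and $G_2$ converge to one and the same function $G(r)$ on $\R\times\Sigma$,
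which does not depend on $s$. By Proposition \ref{prstraight},
$G_i=x_i-\frac\beta2|y_i|-a_i^\pm+o(1)$ as $y_i\to\pm\infty$. So \eqref{align} and
Lemma \ref{leposition}(a) give
\[
G(r\circ F_\infty)-G(r)\to-S_*<0\qquad\text{as }r\to\infty .
\]
This again contradicts \eqref{rr}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thwing}]
Suppose that $M_1$ and $M_2$ are not isometric.

{\it Step 1. For small $\eta$, the solution $F$ exists for all time and
$\lam_1^2\le1+C\eta$.}

Put $q=\lam_1^2-1$ and $\mu=5e^{2c}\eta$. By \eqref{lip0}, $q\le5\eta$ at $t=0$. By
\eqref{eqlam}, $\PP q\le2c\,q_+$ as long as $q\le1$. So $F$ exists on $[0,1]$ with
$q\le\mu$.

Let $t_0>1$ be a time such that $F$ exists on $[0,t_0]$ with $q\le4\mu$. On $[1,t_0]$
consider
\[
\tilde q=q-\mu(1+Y\circ F).
\]
Where $Y\circ F\ge1$, Lemma \ref{lemargin} gives $\lam_2<1$. There
$\PP\tilde q\le0$, by \eqref{eqlam} and \eqref{barrier}. Where $Y\circ F<1$, the same
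two inequalities give
\[
\PP\tilde q\le2(q_+-3\mu)\,R_2\circ F\le2c\,\tilde q_+ .
\]
Since $\tilde q\le0$ at $t=1$, the maximum principle yields $q\le3\mu$ on $[0,t_0]$.
By $\PP q\le2c\,q_+$, the solution then continues with $q\le4\mu$ for a further time
which depends only on $c$. Repeating this proves Step 1.

{\it Step 2. Letting $\eta\to0$.}

Take $\eta_j\to0$, with solutions $F_j$. Choose $t_j\ge j$ so large that
$S\le m+\e+1/j$ on $M_1$ for $t\ge t_j-j$. By Step 1 and Lemma \ref{leposition}(a),
the maps $F_j(\cdot,t_j+t)$ subconverge to a solution $F^\e:M_1\times\R\to M_2$ of
\eqref{hmf} with $\lam_1\le1$. The first component of the estimate for $W$ shows that
$w^\e=u_2\circ F^\e-u_1$ satisfies
\begin{equation}\label{winf}
w^\e\to-\sqrt c\,\e\qquad\text{uniformly as }d_1\to\infty .
\end{equation}

The functions $u_2\circ F_j-u_1$ are uniformly Lipschitz. For $t\ge t_j-j$, every
point lies within a fixed distance of $\{D\ge H\}$. So these functions are uniformly
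bounded for such $t$, and $w^\e$ is bounded. Moreover $F_j(\cdot,t_j)$ is onto, and by
the same bound the preimages of $p_2$ lie in a fixed sublevel set of $u_1$. Hence
$F^\e(z_\e,0)=p_2$ for some $z_\e\in M_1$.

We claim that
\begin{equation}\label{wlow}
w^\e\ge-\sqrt c\,\e\qquad\text{on }M_1\times\R .
\end{equation}
If the infimum were smaller, then by \eqref{winf} a minimizing sequence would stay
within bounded distance of the axis. In a limit along this sequence we would get a
function on $M_1\times\R$ or $(\R\times\Sigma)\times\R$ which attains its infimum. It
is a supersolution by \eqref{eqw}, so it is constant at all earlier times. But it
still satisfies \eqref{winf}. This contradiction proves \eqref{wlow}.

{\it Step 3. Letting $\e\to0$.}

Evaluating \eqref{wlow} at $(z_\e,0)$ gives $u_1(z_\e)\le\sqrt c\,\e$. So
$z_\e\to p_1$. A subsequence of $F^\e$ therefore converges to a solution
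$F:M_1\times\R\to M_2$ of \eqref{hmf} with
\[
\lam_1\le1,\qquad w\ge0,\qquad w(p_1,0)=0 .
\]
By \eqref{eqw} and the strong maximum principle, $w\equiv0$ for $t\le0$. Since
$\Ric>0$ on $M_2$, \eqref{eqw} then forces $\lam_1=\lam_2=\lam_3=1$. Thus
$F(\cdot,0)$ is a local isometry between complete, simply connected manifolds. It is
an isometry, contrary to our assumption.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
As in the proof of Theorem \ref{thlimit}, the breather extends to a complete flow on
$M\times\R$ with bounded curvature. By \cite{Ch} its sectional curvature is
nonnegative. In dimension three this means that the curvature operator is
nonnegative. So Theorem \ref{thlimit} shows that it is a steady gradient soliton.

If the sectional curvature is not everywhere positive, the universal cover splits
off a line \cite{H1}. The other factor is a two dimensional steady gradient soliton,
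so it is flat or a cigar \cite{H4}. This gives (a) or (b). If the curvature is
positive, then by Theorem \ref{thlai} the soliton is the Bryant soliton or a flying
wing of some angle $\alpha$. In the last case it is homothetic to
$\mathcal W_\alpha$, by Theorem \ref{thwing}.
\end{proof}

\end{document}
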